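\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\title[General linear groups over free algebras]{General linear groups over free algebras: higher Kazhdan property and the rational Rank Theorem}
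\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R=\mathbb{F}_q\langle x_1,\dots,x_m\rangle$ be a free associative algebra over a finite field, with $m\geq1$. Ershov and Jaikin-Zapirain proved that the noncommutative universal lattice $\GL_n(R)$ has Kazhdan's property (T) for $n\geq3$. We extend this theorem to higher degrees, in the optimal range: if $q\geq3$, then the cohomology of $\GL_n(R)$ with coefficients in any unitary representation vanishes in degrees $1,\dots,n-2$. We also prove, for every $q$, that $\GL_n(R)$ is of type $\mathrm{FP}_{n-2}$ but not of type $\mathrm{FP}_{n-1}$ over $\mathbb{Q}$. Both results come from the action of this group on a highly acyclic complex of norms on $R^n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A lattice in a simple group of rank $r$ is expected to have very little cohomology in degrees below $r$. In positive characteristic, the basic non-uniform example is $\SL_n(\mathbb{F}_q[t])$, for which $r=n-1$. This group acts on a Bruhat--Tits building with finite stabilizers and with a sector as fundamental domain \cite{Sou79}. Abels \cite{Abe91} and Abramenko \cite{Abr96} used this action to compute its finiteness length when $q$ is large compared with $n$. The statement for all $q$ is a case of the Rank Theorem.

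\begin{theorem}[\cite{BW07,BKW13}]\label{thm rank}
The group $\SL_n(\mathbb{F}_q[t])$ is of type $\mathrm{F}_{n-2}$ but not of type $\mathrm{FP}_{n-1}$.
\end{theorem}

The same threshold appears for unitary coefficients. Following Bader and Sauer \cite{BS23}, a group $\Gamma$ has \emph{property} $[T_d]$ if $H^j(\Gamma,\pi)=0$ for $1\leq j\leq d$ and every unitary representation $\pi$. For countable groups, $[T_1]$ is property (T). The first results in higher degrees are due to Garland \cite{Gar73}. Bader and Sauer proved $[T_{r-1}]$ for all lattices in simple $p$-adic groups of rank $r$, and they expect the same in positive characteristic \cite[Remark 3]{BS25}. Marchionna's work on twin buildings confirms this for $\SL_n(\mathbb{F}_q[t])$ when $q$ is large.

\begin{theorem}[\cite{Mar26}]\label{thm mar}
If $n\geq3$ and $(q-1)/\sqrt q>2(n-1)$, then $\SL_n(\mathbb{F}_q[t])$ has property $[T_{n-2}]$.
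\end{theorem}

The ring $\mathbb{F}_q[t]$ is the case $m=1$ of the free associative algebra $R=\mathbb{F}_q\langle x_1,\dots,x_m\rangle$. The elementary group $\mathrm{E}_n(R)$ has finite index in $\GL_n(R)$ \cite{Coh66}. It maps onto $\mathrm{E}_n(R')$ for every $m$-generated $\mathbb{F}_q$-algebra $R'$, so it is the characteristic $p$ version of the \emph{noncommutative universal lattice} of \cite{EJ10}. For $m\geq2$ it comes with no ambient algebraic group over a local field. In low degrees, it nevertheless behaves like a lattice of rank $n-1$.

\begin{theorem}[\cite{EJ10,KM99}]\label{thm low}
The group $\GL_n(R)$ has property {\rm(T)} if $n\geq3$, and it is finitely presented if $n\geq4$.
\end{theorem}

The first assertion is due to Ershov and Jaikin-Zapirain, and the second to Krsti\'c and McCool. They raise the problem of whether the analogy persists in all degrees below the rank. The purpose of this article is to show that it does, for unitary cohomology when $q\geq3$ (Theorem~\ref{main T}) and for finiteness properties over $\mathbb{Q}$ (Theorem~\ref{main FP}).

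The first part of the article (\S\ref{sec norms}--\S\ref{sec linear}) replaces the building by a poset of norms and studies the local structure of a cocompact piece of it. The second part (\S\ref{sec unimodular}--\S\ref{sec groups}) compares this piece with the whole poset by means of commutative unipotent groups, and draws the consequences for $\GL_n(R)$.

\section{Main results}\label{sec main}

Throughout, $k=\mathbb{F}_q$ has characteristic $p$, $R=k\langle x_1,\dots,x_m\rangle$ with $m\geq1$, and $\Gamma=\GL_n(R)$.

\begin{theorem}\label{main T}
Let $n\geq3$ and $q\geq3$. Then $H^j(\Gamma,\pi)=0$ for every unitary representation $\pi$ and every $1\leq j\leq n-2$. The range is optimal: $\Gamma$ does not have property $[T_{n-1}]$.
\end{theorem}

The hypothesis on $q$ depends neither on $n$ nor on $m$. Thus Theorem~\ref{main T} improves on Theorem~\ref{thm mar} even for $m=1$.

\begin{theorem}\label{main FP}
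Let $n\geq2$ and let $q$ be arbitrary. Then $\Gamma$ is of type $\mathrm{FP}_{n-2}(\mathbb{Q})$ but not of type $\mathrm{FP}_{n-1}(\mathbb{Q})$.
\end{theorem}

Both theorems pass to subgroups of finite index, such as $\mathrm{E}_n(R)$ and the congruence subgroups. By \cite[Theorem 5.1]{DGLT20}, a finitely presented group with property $[T_2]$ is stable for the Frobenius norm. Together with Theorem~\ref{thm low}, this gives:

\begin{corollary}
Let $q\geq3$ and let $\Lambda$ have finite index in $\Gamma$. Then $H^j(\Lambda,\mathbb{Q})=0$ for $1\leq j\leq n-2$. If $n\geq4$, then $\Lambda$ is Frobenius stable.
\end{corollary}

We do not prove Theorem~\ref{main T} for $q=2$, nor the positive part of Theorem~\ref{main FP} with integral coefficients.

The two theorems have a common geometric source. For $0\leq s\leq n$, let $\Gamma_s$ be the finite group of matrices
\begin{equation}\label{eq Gamma s}
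\begin{pmatrix}g&u\\0&h\end{pmatrix},\qquad g\in\GL_s(k),\quad h\in\GL_{n-s}(k),
\end{equation}
in which the entries of $u$ have degree at most $1$. Let $\cX$ be the simplicial complex with vertex set $\bigsqcup_s\Gamma/\Gamma_s$ whose maximal simplices are the translates of $(\Gamma_0,\dots,\Gamma_n)$.

\begin{theorem}\label{main acyclic}
For every $q$, one has $\widetilde H_j(\cX,\mathbb{Q})=0$ for $j\leq n-3$.
\end{theorem}

The vertices of $\cX$ are the \emph{balanced} norms on $R^n$, that is, those whose weights lie in $\{0,1\}$. We pass from the contractible poset of all norms with non-negative weights to the balanced ones by increasing the number $r$ of weights which are at most $1$. An infinite commutative unipotent group acts on a model of the $r$-th step. At each non-trivial character of this group, the homology of the step is controlled by a tensor product. One factor vanishes below degree $r-1$ (Proposition~\ref{prop linear}) and the other below degree $n-r-1$ (Proposition~\ref{prop unimodular}). The sum of these degrees is independent of $r$, which is why the optimal range is reached.

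Our local tool is Garland's method, in the form given to it by \cite{DJ02,EJ10,Kas11,GRO22}. It is used twice: to prove that some finite descending links are highly acyclic, and to pass from Theorem~\ref{main acyclic} to Theorem~\ref{main T}. This double use also appears in \cite{Mar26}, for twin buildings.

\section{Notation on posets, angles and characters}

\subsection{Posets and simplicial complexes}

Homology has complex coefficients. A complex is \emph{$d$-acyclic} if its reduced homology vanishes in degrees $\leq d$. Thus $(-1)$-acyclic means non-empty, and every complex is $(-2)$-acyclic. We identify a poset with its order complex, and we use the following standard facts (see \cite[\S1, \S7]{Qui78}).
\begin{itemize}
\item[(P1)] The join of an $a$-acyclic and a $b$-acyclic complex is $(a+b+2)$-acyclic.
\item[(P2)] Suppose that $X$ is built from a full subcomplex $X'$ by adding successive sets of pairwise non-adjacent vertices. If the link of each new vertex in the part already built is $(d-1)$-acyclic, then $H_j(X,X')=0$ for $j\leq d$.
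\item[(P3)] Comparable poset maps are homotopic. A non-empty poset in which any two elements have an upper bound is contractible.
\item[(P4)] A poset map $f:X\to Y$ is a homotopy equivalence if all the $f^{-1}(Y_{\leq y})$ are contractible.
\item[(P5)] For a poset map $f:X\to Y$, there is a natural spectral sequence
\[E^2_{ij}=H_i\big(Y,\ y\mapsto H_j(f^{-1}(Y_{\geq y}))\big)\Longrightarrow H_{i+j}(X),\]
where a chain of $Y$ carries the coefficient group of its largest term.
\end{itemize}
We write $H_*(f)$ for the relative homology of a map $f$.

\subsection{Angles between subspaces}

For closed subspaces $\cH_1,\cH_2$ of a Hilbert space, $\cos(\cH_1,\cH_2)$ is the supremum of $|\langle v_1,v_2\rangle|$ over the vectors $v_i\in\cH_i$ of norm at most $1$ which are orthogonal to $\cH_1\cap\cH_2$. Kassabov \cite[\S4]{Kas11} proved that, if $\cos(\cH_s,\cH_t)\leq c_{st}<1$ for $1\leq s<t\leq3$, then
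\begin{equation}\label{eq kassabov}
\cos(\cH_1\cap\cH_3,\cH_2\cap\cH_3)\leq\frac{c_{12}+c_{13}c_{23}}{\sqrt{(1-c_{13}^2)(1-c_{23}^2)}}.
\end{equation}
The next lemma is a form of the decomposition theorem of Grinbaum-Reizis and Oppenheim \cite[Theorem 2.6]{GRO22}. We include its short derivation from \eqref{eq kassabov}.

\begin{lemma}\label{lem angles}
Let $\cH_1,\dots,\cH_l$ be closed subspaces of $\cH$. Put $\cH_J=\bigcap_{s\in J}\cH_s$, with $\cH_\emptyset=\cH$. Assume that $\cos(\cH_s,\cH_t)\leq c_{st}$ and that the form $\sum_sy_s^2-2\sum_{s<t}c_{st}y_sy_t$ is positive definite. Then the sequence of alternating sums of inclusions
\begin{equation}\label{eq koszul}
0\to\cH_{\{1,\dots,l\}}\to\cdots\to\bigoplus_{|J|=2}\cH_J\xrightarrow{\partial_2}\bigoplus_{|J|=1}\cH_J\xrightarrow{\partial_1}\cH
\end{equation}
is exact at each term with $|J|\geq1$.
\end{lemma}

\begin{proof}
Let $P_{st}$ be the orthogonal projection onto $\cH_s\cap\cH_t$. For $v=(v_s)\in\ker\partial_1$,
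\begin{align*}
\|\partial_2^*v\|^2&=\Big\|\sum_sv_s\Big\|^2+\sum_{s<t}\|P_{st}v_s-P_{st}v_t\|^2\\
&\geq\sum_s\|v_s\|^2+2\sum_{s<t}\operatorname{Re}\langle v_s-P_{st}v_s,\,v_t-P_{st}v_t\rangle\\
&\geq\sum_s\|v_s\|^2-2\sum_{s<t}c_{st}\|v_s\|\|v_t\|.
\end{align*}
So $\partial_2^*$ is bounded below on $\ker\partial_1$, and $\partial_2$ maps onto $\ker\partial_1$.

For $|J|\geq2$ we use induction on $l$. The terms with $l\notin J$ form the complex of $\cH_1,\dots,\cH_{l-1}$. The quotient is the complex of the subspaces $\cH_s\cap\cH_l$ of $\cH_l$, shifted by one. Both satisfy the hypothesis. Indeed, for the second one, the matrix provided by \eqref{eq kassabov} is a Schur complement of the original matrix, rescaled to have diagonal entries $1$. The long exact sequence completes the proof.
\end{proof}

Let $\mathcal{G}$ be a finite bipartite graph without isolated vertices. Let $\lambda(\mathcal{G})$ be the norm of the two-step simple random walk on one side of $\mathcal{G}$, acting on the functions of mean zero for the stationary measure. It does not depend on the side, and it is $0$ for a complete bipartite graph. If $\lambda(\mathcal{G})<1$, then $\mathcal{G}$ is connected. In that case $\sqrt{\lambda(\mathcal{G})}$ is the cosine between the two spaces of functions on edges which depend only on the left, respectively the right, endpoint.

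\subsection{Characters}

Let $A$ be an elementary abelian $p$-group, possibly infinite. For a character $\chi:A\to\mathbb{C}^\times$ and a $\mathbb{C}A$-module $Z$, put $Z_\chi=Z\otimes_{\mathbb{C}A}\mathbb{C}_\chi$.

\begin{lemma}\label{lem characters}
The functor $Z\mapsto Z_\chi$ is exact. If $Z_\chi=0$ for all $\chi$, then $Z=0$.
\end{lemma}

\begin{proof}
The module $Z_\chi$ is the direct limit, over the finite subgroups $A_0$, of the $\chi|_{A_0}$-isotypic components of $Z$, with projections as transition maps. This gives exactness. Let $z\neq0$. The characters of $A_0$ in which $z$ has a non-zero component form an inverse system of non-empty finite sets. An element $\chi$ of its limit satisfies $Z_\chi\neq0$.
\end{proof}

\section{The poset of norms on a free module}\label{sec norms}

Let $V$ be the span of $x_1,\dots,x_m$, so that $R=\bigoplus_dV^{\otimes d}$. Modules are right modules, and graded modules are bounded below. The rank of a free module is well defined, since $R$ maps onto $k$. The first two lemmas are instances of Cohn's weak algorithm \cite[Chapter 2]{Coh06}.

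\begin{lemma}\label{lem graded}
A graded module $E$ is free if and only if the multiplication $E\otimes_kV\to E$ is injective. In that case, any homogeneous $k$-basis of a complement of $EV$ is an $R$-basis. Graded submodules of graded free modules are free.
\end{lemma}

\begin{proof}
Injectivity holds for free modules and passes to submodules. If it holds and $E=C\oplus EV$ with $C$ graded, then $E_d=C_d\oplus(E_{d-1}\otimes V)$. By induction on $d$, the map $C\otimes R\to E$ is bijective.
\end{proof}

\subsection{Norms}

Let $M$ be a free module of rank $n\geq1$.

\begin{definition}
A \emph{norm} on $M$ is a function $\nu:M\to\mathbb{Z}\cup\{-\infty\}$ of the form
\[\nu\Big(\sum_ie_ir_i\Big)=\max_i\,(a_i+\deg r_i),\]
where $(e_i)$ is a basis, said to be \emph{orthogonal}, and the $a_i$ are integers, called the \emph{weights}. We set $M^\nu_d=\{v:\nu(v)\leq d\}$ and $\gr^\nu M=\bigoplus_dM^\nu_d/M^\nu_{d-1}$.
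\end{definition}

The weights are the degrees of the generators of the graded free module $\gr^\nu M$, so they depend only on $\nu$. Let $|\nu|$ be their sum. We order norms pointwise. Let $\cP=\cP(M)$ be the poset of norms with non-negative weights, and let $\cB=\cB(M)$ be the subposet of \emph{balanced} norms, whose weights lie in $\{0,1\}$.

The submodule $M^\nu_dR$ is spanned by the $e_i$ with $a_i\leq d$. If $\mu\leq\nu$, it is a direct summand of $M^\mu_dR$. If moreover the ranks agree, then the two modules are equal, because a complement $C$ satisfies $C=CV$. In particular, $\cB$ is a lower set of $\cP$.

\begin{lemma}\label{lem max}
The maximum of two norms is a norm. The restriction of a norm to a free submodule of finite rank is a norm. Any lift of a homogeneous basis of $\gr^\nu M$ is an orthogonal basis for $\nu$.
\end{lemma}

\begin{proof}
A norm $\mu$ is bounded below on non-zero vectors, its sublevel sets are $k$-subspaces, and
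\[\mu(v_1x_1+\dots+v_mx_m)=1+\max_i\mu(v_i)\qquad\text{for all }v_1,\dots,v_m.\]
These three properties pass to maxima and to restrictions. For any function having them, the associated graded module is free by Lemma~\ref{lem graded}. A lift of a homogeneous basis defines a map from a filtered free module which is bijective on associated graded modules. Since the filtrations are exhaustive and bounded below, it is an isomorphism of filtered modules.
\end{proof}

By (P3), the poset $\cP$ is contractible.

\subsection{Short chains}

A chain $\mu_0<\dots<\mu_j$ of norms is \emph{short} if $\mu_0\geq\mu_j-1$.

\begin{lemma}\label{lem interval}
Let $\nu$ be a norm and $E=\gr^\nu M$. The assignment
\[\mu\longmapsto S=\bigoplus_dM^\mu_{d-1}/M^\nu_{d-1}\]
is an order-reversing isomorphism from $\{\mu:\nu-1\leq\mu\leq\nu\}$ onto the poset of graded direct summands of $E$. The norm $\nu_S$ corresponding to $S$ is obtained by lowering by one the weights of the generators of $S$. Every short chain has a common orthogonal basis.
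\end{lemma}

\begin{proof}
We have $M^\nu_{d-1}\subseteq M^\mu_{d-1}\subseteq M^\nu_d\subseteq M^\mu_d$. Hence $S$ is a graded submodule which determines $\mu$, and $E/S$ embeds in $\gr^\mu M$. So $E/S$ is free, and $S$ is a summand.

Conversely, given a chain of graded summands, Lemma~\ref{lem graded} provides a homogeneous basis of $E$ such that each of them is spanned by a part of it. Lift it to an orthogonal basis. Lowering the weights of the part which spans $S$ gives a norm that is sent to $S$.
\end{proof}

For $\nu\in\cP$, let $I(\nu)=\{\mu\in\cP:\nu-1\leq\mu<\nu\}$. The map
\begin{equation}\label{eq retraction}
\mu\longmapsto\max(\mu,\nu-1)
\end{equation}
is a deformation retraction of $\cP_{<\nu}$ onto $I(\nu)$. With Lemma~\ref{lem interval}, it shows that $\mu<\nu$ implies $|\mu|<|\nu|$.

\begin{lemma}\label{lem short}
\begin{enumerate}
\item A lower set of $\cP$ which contains all the norms of $\cP$ having a zero weight is acyclic.
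\item Let $\cU$ be an upper set of a subposet $\cQ\subseteq\cP$, and assume that $I(\nu)\subseteq\cQ$ for all $\nu\in\cU$. Then $H_*(\cQ,\cQ\smallsetminus\cU)$ is computed by the subcomplex spanned by the short chains with largest term in $\cU$. In particular, it depends only on $\cU$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Add the missing norms $\nu$ by increasing $|\nu|$. The link of $\nu$ is $\cP_{<\nu}\simeq I(\nu)$, and $I(\nu)$ has the least element $\nu-1$. Apply (P2).

(2) Filter both complexes by the value of $|\cdot|$ on the largest term of a chain. Up to a shift, the graded pieces are the sums over $\nu\in\cU$ of the augmented chain complexes of $I(\nu)$ and of $\cQ_{<\nu}$, respectively. The map \eqref{eq retraction} retracts $\cQ_{<\nu}$ onto $I(\nu)$.
\end{proof}

\section{Finite complexes of graded summands}\label{sec local}

Let $E$ be a graded free module of rank $r\geq1$, with $b$ generators of degree $1$ and $r-b$ generators of degree $0$. Let $\Omega(E)$ be the poset of proper non-zero graded summands $S$ having exactly $\min(\operatorname{rk}S,b)$ generators of degree $1$. Equivalently, either $S$ is generated in degree $1$, or $E/S$ is generated in degree $0$. For $S\in\Omega(E)$, counting generators gives
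\[\Omega(E)_{<S}=\Omega(S),\qquad\Omega(E)_{>S}\cong\Omega(E/S).\]
For a proper subspace $L\subset E_1$, put
\[\Omega(E,L)=\{S\in\Omega(E):S_1\not\subseteq L\},\]
so that $\Omega(E,0)=\Omega(E)$. When $m=1$, the poset $\Omega(E)$ consists of the subspaces transversal to a given one. Such complexes are treated in \cite{Abr96} for large $q$.

\subsection{Rank three}

\begin{lemma}\label{lem rank three}
Let $r=3$ and let $L$ be a hyperplane of $E_1$. We have the following upper bounds:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccc}
&b=3&b=2&b=1&b=0\\\hline
\lambda(\Omega(E))&\frac q{(q+1)^2}&\frac1{q+1}&\frac1{q+1}&\frac q{(q+1)^2}\\
\lambda(\Omega(E,L))&\frac1{q+1}&\frac1q&\frac q{q^2-1}&
\end{array}
\]
\end{lemma}

\begin{proof}
For $b\in\{0,3\}$, the graph $\Omega(E)$ is the incidence graph of the projective plane over $k$, for which $\lambda=q/(q+1)^2$.

Let $\mathbb{A}=k^2\otimes V$. Call \emph{block} a coset of a subspace $\ell\otimes V$, where $\ell\subset k^2$ is a line, and let $\mathcal{G}_V$ be the incidence graph of points and blocks. A non-trivial character of $\mathbb{A}$ is trivial on at most one $\ell\otimes V$. By Parseval's identity, a function $f$ on $\mathbb{A}$ with sum zero therefore satisfies
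\begin{equation}\label{eq blocks}
\sum_{Z\text{ block}}\frac1{|Z|}\Big|\sum_{z\in Z}f(z)\Big|^2\leq\|f\|^2.
\end{equation}
Now take a subgraph in which each point has $e$ neighbours and each block keeps at least a proportion $\theta$ of its points. Let $T$ be the two-step walk on its points. The stationary measure is uniform, and extending $f$ by zero in \eqref{eq blocks} gives $\langle Tf,f\rangle\leq\|f\|^2/(e\theta)$. So this subgraph has $\lambda\leq1/(e\theta)$. In particular,
\begin{equation}\label{eq GV}
\lambda(\mathcal{G}_V)\leq1/(q+1).
\end{equation}

If $b=3$, then $\Omega(E,L)$ is the incidence graph of the affine plane, which is $\mathcal{G}_k$.

If $b=2$, write $E_1=V\oplus C$ with $\dim C=2$. The elements of rank two are generated by the graphs of the maps $C\to V$, and those of rank one by the graphs of maps from a line of $C$ to $V$. So $\Omega(E)\cong\mathcal{G}_V$, with the elements of rank two as points. In $\Omega(E,L)$, each remaining point loses exactly one neighbour, because $L$ meets its graph in a line. Each remaining block keeps all its points. Thus $e=q$ and $\theta=1$.

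If $b=1$, write $E_1=(E_0\otimes V)\oplus kc$. The elements of rank one are the $(c+z)R$ with $z\in E_0\otimes V$, and those of rank two are the $\ell R\oplus(c+z)R$. So $\Omega(E)\cong\mathcal{G}_V$, with the elements of rank one as points. The points removed in $\Omega(E,L)$ are the zeros of a non-zero affine function, and a block is removed only when all its points are. Thus $e=q+1$ and $\theta=(q-1)/q$.
\end{proof}

\subsection{Arbitrary rank}

\begin{proposition}\label{prop local}
For every $q$ and every proper subspace $L\subset E_1$, the poset $\Omega(E,L)$ is $(r-3)$-acyclic.
\end{proposition}

\begin{proof}
For $r=1$ there is nothing to prove. For $r\geq2$, the spaces $S_1$, with $S\in\Omega(E)$ of rank one, span $E_1$. So $\Omega(E,L)$ is non-empty, which settles $r=2$. By the same remark, each element of $\Omega(E,L)$ contains one of rank one. Hence all maximal chains have $r-1$ terms. We now assume $r\geq3$ and use induction.

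\textbf{First step:} we may assume that $b\geq1$ and that $L$ is a hyperplane.

If $b=0$, then $\Omega(E,L)$ is the poset of proper subspaces of $E_0$ not contained in the proper subspace $\{v:vV\subseteq L\}$. After a shift of degrees, this is an instance of the case $b=r$.

Next, choose a hyperplane $L'\supseteq L$. Build $\Omega(E,L)$ from $\Omega(E,L')$ by adding the missing elements $S$ by increasing rank. The link of $S$ is $\Omega(S,L\cap S_1)*\Omega(E/S,L'/S_1)$. It is $(r-4)$-acyclic by induction and (P1). By (P2), it suffices to treat $L'$.

\textbf{Second step:} $\Omega(E,L)$ is connected.

For $r=3$ this follows from Lemma~\ref{lem rank three}. For $r\geq4$, it suffices to connect the elements of rank one. These correspond to the lines of $E_1$ lying neither in $E_0V$ nor in $L$.

Let $b\geq2$. Two such lines which are independent modulo $E_0V$ generate an element of rank two. If they are dependent, there is a third one which is independent of both, because $E_1$ is not a union of two proper subspaces.

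Let $b=1$, $E_1=(E_0\otimes V)\oplus kc$ and $L=\ker\eta$. The elements of rank one are the $z\in E_0\otimes V$ with $\eta(c+z)\neq0$. Two of them lie in a common element if their difference lies in $F\otimes V$ for a hyperplane $F\subset E_0$. Choose a line $\ell\subset E_0$ with $\eta(\ell\otimes V)=\eta(E_0\otimes V)$. As $\dim E_0\geq3$, there are distinct hyperplanes $F,F'\supset\ell$. For two elements $z,z'$, the set $(z+F\otimes V)\cap(z'+F'\otimes V)$ is non-empty and stable under translation by $\ell\otimes V$. It thus contains a point $z''$ with $\eta(z'')=\eta(z)$, and this point is connected to both $z$ and $z'$.

\textbf{Third step:} conclusion.

The link of a non-empty chain is a join of posets of the same kind and of smaller rank. By induction and the second step, all links of positive dimension are connected, including $\Omega(E,L)$ itself. So any two maximal chains containing a given chain are joined by a gallery of such maximal chains.

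Let $\cH$ be the space of functions on the maximal chains $S^1\subset\dots\subset S^{r-1}$. Let $\cH_s$ consist of those which do not depend on $S^s$. Then $\cH_J$ is the space of functions on the chains in which exactly the ranks in $J$ are missing. Up to signs, \eqref{eq koszul} is the augmented cochain complex of $\Omega(E,L)$. It remains to verify the hypothesis of Lemma~\ref{lem angles}.

The pair $(\cH_s,\cH_t)$ is an orthogonal sum over the links of the chains missing the ranks $s$ and $t$. If $|s-t|\geq2$, these links are complete bipartite and the cosine is $0$. Let $t=s+1$, and put $S^0=0$, $S^r=E$. The links are $\Omega(S^{s+2}/S^{s-1})$ if $s\geq2$, and $\Omega(S^3,L\cap S^3_1)$ if $s=1$. The module $S^{s+2}/S^{s-1}$ has $3$, $2$, $1$ or $0$ generators of degree $1$ according as $s\leq b-2$, $s=b-1$, $s=b$ or $s>b$. We take for $c_{s,s+1}^2$ the corresponding entry of Lemma~\ref{lem rank three}.

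The pivots of the resulting tridiagonal matrix are $d_1=1$ and $d_{s+1}=1-c_{s,s+1}^2/d_s$. For $s=1$ as well as for $s\geq2$, one finds
\[
d_{s+1}=\frac q{q+1}\ \ (s\leq b-2),\qquad
d_{s+1}=\frac{q-1}q\ \ (s=b-1),\qquad
d_{s+1}=1-\frac q{q^2-1}\ \ (s=b).
\]
The last value is at least $1/(q+1)$ since $q\geq2$. For $s>b$, the inequality $d_s\geq1/(q+1)$ implies $d_{s+1}\geq1-q/(q+1)=1/(q+1)$. All pivots are positive, so the form is positive definite.
\end{proof}

\section{Balanced norms and linear maps}\label{sec linear}

\begin{proposition}\label{prop linear}
Let $N$ be a free module of rank $r\geq1$, and let $\xi$ be a non-zero $k$-linear map from $N$ to a vector space. Let $K_\xi=\{\tau\in\cB(N):\xi(N^\tau_1)=0\}$. Then
\[H_j\big(\cB(N),\cB(N)\smallsetminus K_\xi\big)=0\qquad\text{for }j\leq r-2.\]
\end{proposition}

\begin{proof}
The set $K_\xi$ is an upper set. By Lemma~\ref{lem short}(2), we may work in the simplicial complex of short chains of $\cB(N)$. For any norm $\tau$, put $\delta(\tau)=\min\{\tau(v):\xi(v)\neq0\}$. Then $K_\xi$ is defined by $\delta\geq2$. Add the vertices of $K_\xi$ by increasing $\delta$ and, for equal $\delta$, by decreasing $|\tau|$. Vertices added at the same time are not adjacent. By (P2), it suffices to show that the earlier neighbours of each $\tau\in K_\xi$ span an $(r-3)$-acyclic complex.

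Let $E=\gr^\tau N$ and $d=\delta(\tau)$. By Lemma~\ref{lem interval}, the balanced neighbours of $\tau$ are:
\begin{itemize}
\item the $\tau_S$, where $S\neq0$ is generated in degree $1$;
\item the $\tau_S+1$, where $S\neq E$ and $E/S$ is generated in degree $0$.
\end{itemize}
Label them $(S,0)$ and $(S,1)$. The norms $\tau_S$ and $\tau_{S'}+1$ are adjacent exactly when $S\subseteq S'$. So the link of $\tau$ is the order complex of the labels, for the product order.

We have $\delta(\tau_S)\in\{d-1,d\}$. A neighbour $(S,0)$ has a smaller sum of weights than $\tau$, and a neighbour $(S,1)$ has a larger one. In both cases, the neighbour is therefore earlier than $\tau$ if and only if $\delta(\tau_S)=d-1$. The map $\xi$ induces a non-zero map $\bar\xi$ on $E_d$, and this condition reads $\bar\xi(S_d)\neq0$. As $S_d=S_1V^{\otimes(d-1)}$, it is equivalent to $S_1\not\subseteq L$, where
\[L=\{v\in E_1:\bar\xi(vV^{\otimes(d-1)})=0\}\neq E_1.\]

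If $E$ is generated in degree $1$, then $(E,0)$ is the largest earlier neighbour, and we get a cone. Otherwise, $(S,\epsilon)\mapsto S$ maps the earlier neighbours onto $\Omega(E,L)$. The preimage of $\Omega(E,L)_{\leq S}$ has a largest element: it is $(S,1)$ if $E/S$ is generated in degree $0$, and $(S,0)$ if not. We conclude by (P4) and Proposition~\ref{prop local}.
\end{proof}

\section{Unimodular subspaces and commutative unipotent groups}\label{sec unimodular}

A non-zero $k$-subspace of $M$ is \emph{unimodular} if it is spanned over $k$ by a part of an $R$-basis. Let $\cF(M)$ be the poset of these subspaces. It has dimension $n-1$, and non-zero subspaces of unimodular subspaces are unimodular. For $W\in\cF(M)$, put $\cF^W(M)=\{C\in\cF(M):C\not\supseteq W\}$.

\begin{lemma}\label{lem F acyclic}
The poset $\cF(M)$ is acyclic.
\end{lemma}

\begin{proof}
The norms of $\cP$ having a zero weight form a lower set, which is acyclic by Lemma~\ref{lem short}(1). Map it to $\cF(M)^{\mathrm{op}}$ by $\nu\mapsto M^\nu_0$. For $C\in\cF(M)$, the set $\{\nu\in\cP:C\subseteq M^\nu_0\}$ is non-empty and stable under maxima. Apply (P3) and (P4).
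\end{proof}

Let $N\neq M$ be a submodule generated by a part of a basis, and let $\bar M=M/N$. For a $k$-subspace $U\subseteq N$, let $\cF(M,N,U)$ be the poset of $k$-subspaces $D\subset M$ such that $D\cap N=U$ and the image of $D$ in $\bar M$ is unimodular. For $U\subseteq U'$, there is a transition map $D\mapsto D+U'$. The commutative group
\[A=\Hom_k(\bar M,N)\]
acts on $M$ by the unipotent $k$-linear maps $v\mapsto v+\phi(\bar v)$. It acts on all these posets, and it commutes with the transition maps. Fix a $k$-linear section $\sigma:\bar M\to M$.

\begin{lemma}\label{lem fourier}
Let $\chi$ be a character of $A$. One of the following holds, and the first holds if $\chi$ is trivial.
\begin{enumerate}
\item $\widetilde H_*(\cF(M,N,U))_\chi=0$ for all $U$.
\item There are $W\in\cF(\bar M)$ and a linear surjection $\xi:N\to W$ such that
\[\widetilde H_*(\cF(M,N,U))_\chi=\begin{cases}H_*\big(\cF(\bar M),\cF^W(\bar M)\big)&\text{if }\xi(U)=0,\\0&\text{otherwise.}\end{cases}\]
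For $U\subseteq U'\subseteq\ker\xi$, the transition map induces the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
A chain of $\cF(M,N,U)$ lying over a chain $C_0\subset\dots\subset C_j$ of $\cF(\bar M)$ is determined by its largest term. These chains form the $A$-orbit of $(\sigma(C_i)+U)_i$. The stabilizer is $A^{C_j}+\Hom_k(\bar M,U)$, where $A^C$ is the group of maps vanishing on $C$. So the orbit contributes one basis vector to the $\chi$-part of the chain complex if $\chi$ is trivial on both summands, and nothing otherwise.

For trivial $\chi$ we get the augmented chain complex of $\cF(\bar M)$, and Lemma~\ref{lem F acyclic} gives (1). For non-trivial $\chi$ the augmentation term disappears. If $\chi$ is trivial on no $A^C$, we get the zero complex.

Otherwise $\chi$ factors through $\Hom_k(C,N)$ for some $C\in\cF(\bar M)$. Fix a non-trivial character $\psi$ of $k$. Then $\chi(\phi)=\psi(\operatorname{tr}(\xi\circ\phi))$ for a non-zero linear map $\xi:N\to C$. Let $W$ be its image. The character $\chi$ is trivial on $A^{C'}$ if and only if $W\subseteq C'$, and it is trivial on $\Hom_k(\bar M,U)$ if and only if $\xi(U)=0$. The basis vectors above now give (2).
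\end{proof}

\begin{proposition}\label{prop unimodular}
If $M$ has rank $n$ and $W\in\cF(M)$, then $H_j(\cF(M),\cF^W(M))=0$ for $j\leq n-2$.
\end{proposition}

\begin{proof}
We use induction on $n$. Add the subspaces $C\supseteq W$ to $\cF^W(M)$ by decreasing dimension $c$. The link of $C$ is the join
\[\cF(M)_{>C}\ *\ \{0\neq C'\subset C:C'\not\supseteq W\}.\]
The first factor is empty if $c=n$, and it equals $\cF(M,CR,C)$ if $c<n$. By Lemma~\ref{lem fourier}, Lemma~\ref{lem characters} and induction, it is $(n-c-2)$-acyclic.

By duality, the second factor is opposite to the poset of proper subspaces of $C^*$ not contained in $W^\perp$. It is $(c-3)$-acyclic by the case $b=r=c$ of Proposition~\ref{prop local}. So the link is $(n-3)$-acyclic, and (P2) applies.
\end{proof}

\section{Acyclicity of the complex of balanced norms}\label{sec acyclic}

Let $M=R^n$. For $1\leq r\leq n$, let $\cZ_r$ be the set of $\nu\in\cP$ having at least $r$ weights in $\{0,1\}$. These are lower sets, and
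\[\cB=\cZ_n\subset\dots\subset\cZ_2\subset\cZ_1.\]
By Lemma~\ref{lem short}(1), $\cZ_1$ is acyclic.

Fix $r<n$, and let $N$ be generated by $r$ vectors of a basis of $M$. Let $\cW_N$ be the set of pairs $(\tau,D)$ with $\tau\in\cB(N)$ and $D\in\cF(M,N,N^\tau_1)$. We order it by
\[(\tau,D)\leq(\tau',D')\iff\tau\leq\tau'\text{ and }D\supseteq D'.\]
Let $f_N:\cW_N\to\cB(N)$ be the projection.

\begin{lemma}\label{lem step}
There is a $\Gamma$-equivariant isomorphism $H_*(\cZ_r,\cZ_{r+1})\cong\bigoplus_NH_*(f_N)$.
\end{lemma}

\begin{proof}
The set $\cZ_r\smallsetminus\cZ_{r+1}$ is the disjoint union of the $\cU_N=\{\nu\in\cP:M^\nu_1R=N\}$, and elements of different $\cU_N$ are incomparable. Put
\[\cQ_N=\{\nu\in\cP:M^\nu_0\subseteq N\text{ and }\nu|_N\in\cB(N)\}.\]
Then $\cU_N$ is the upper set of $\cQ_N$ defined by $M^\nu_1\subseteq N$. Let $\nu\in\cU_N$ and $\mu\in I(\nu)$. We have $M^\mu_0\subseteq M^\nu_1\subseteq N$ and $\mu|_N\leq\nu|_N$, so $\mu\in\cQ_N$. Applying Lemma~\ref{lem short}(2) to $\cZ_r$ and to each $\cQ_N$, we get
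\[H_*(\cZ_r,\cZ_{r+1})\cong\bigoplus_NH_*(\cQ_N,\cQ_N\smallsetminus\cU_N).\]

For $\nu\in\cQ_N$, the inclusion $\gr^\nu N\subseteq\gr^\nu M$ is an equality in degree $0$, and $\gr^\nu N$ is generated in degrees $0$ and $1$. By Lemmas~\ref{lem graded} and~\ref{lem max}, an orthogonal basis of $N$ extends to one of $M$ by vectors of weight at least $1$. The image of $M^\nu_1$ in $M/N$ is the $k$-span of the added vectors of weight $1$. We thus have poset maps
\[\cQ_N\to\cB(N),\quad\nu\mapsto\nu|_N,\qquad\qquad\cQ_N\smallsetminus\cU_N\to\cW_N,\quad\nu\mapsto(\nu|_N,M^\nu_1),\]
which are compatible with $f_N$. The preimages of the elements below $\tau$, respectively below $(\tau,D)$, are
\[\{\nu\in\cQ_N:\nu|_N\leq\tau\}\quad\text{and}\quad\{\nu\in\cQ_N:\nu|_N\leq\tau,\ D\subseteq M^\nu_1\}.\]
Both sets are stable under maxima. To see that they are non-empty, extend a $\tau$-orthogonal basis of $N$ to a basis of $M$ which contains a $k$-basis of a complement of $N^\tau_1$ in $D$, and give weight $1$ to the new vectors. By (P3) and (P4), both maps are homotopy equivalences. All the maps used are canonical, which gives equivariance.
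\end{proof}

\begin{proposition}\label{prop step}
For $1\leq r<n$ and $j\leq n-2$, one has $H_j(\cZ_r,\cZ_{r+1})=0$.
\end{proposition}

\begin{proof}
The group $A=\Hom_k(\bar M,N)$ acts on $\cW_N$, and $f_N$ is $A$-invariant. By Lemmas~\ref{lem step} and~\ref{lem characters}, it suffices to prove that $H_j(f_N)_\chi=0$ for $j\leq n-2$ and every character $\chi$.

The map $(\tau',D)\mapsto(\tau,D+N^\tau_1)$ is a deformation retraction of $f_N^{-1}(\cB(N)_{\geq\tau})$ onto $f_N^{-1}(\tau)$. So (P5) and Lemma~\ref{lem characters} give a spectral sequence
\[E^2_{ij}=H_i\big(\cB(N),\ \tau\mapsto H_j(\cF(M,N,N^\tau_1))_\chi\big)\Longrightarrow H_{i+j}(\cW_N)_\chi.\]
If $\chi$ is trivial, Lemma~\ref{lem fourier} shows that the coefficients are $\mathbb{C}$ for $j=0$ and zero for $j>0$. Then $f_N$ induces an isomorphism on $\chi$-parts, and $H_*(f_N)_\chi=0$.

Let $\chi$ be non-trivial. By Lemma~\ref{lem fourier}, either $E^2=0$, or
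\[E^2_{ij}=H_i\big(\cB(N),\cB(N)\smallsetminus K_\xi\big)\otimes H_j\big(\cF(\bar M),\cF^W(\bar M)\big).\]
By Propositions~\ref{prop linear} and~\ref{prop unimodular}, this vanishes unless $i\geq r-1$ and $j\geq n-r-1$. So $H_l(\cW_N)_\chi=0$ for $l\leq n-3$. As $A$ acts trivially on $\cB(N)$, we have $H_{l+1}(f_N)_\chi\cong H_l(\cW_N)_\chi$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main acyclic}]
Since $\cZ_1$ is acyclic, Proposition~\ref{prop step} shows that $\cB$ is $(n-3)$-acyclic. By Lemma~\ref{lem short}(2), the complex of short chains of $\cB$ has the same homology as $\cB$.

Let $\nu_s$ be the norm for which the standard basis is orthogonal, with $s$ weights $0$ followed by $n-s$ weights $1$. Its stabilizer is the group $\Gamma_s$ of \eqref{eq Gamma s}. By Lemma~\ref{lem interval}, every short chain of $\cB$ is a translate of a subchain of $\nu_n<\dots<\nu_0$. Hence the complex of short chains is $\cX$.
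\end{proof}

\section{Finiteness properties and unitary cohomology of $\GL_n(R)$}\label{sec groups}

The group $\Gamma$ acts on $\cX$ with finite stabilizers and finitely many orbits of simplices. By Theorem~\ref{main acyclic},
\begin{equation}\label{eq resolution}
C_{n-2}(\cX)\to\cdots\to C_0(\cX)\to\mathbb{C}\to0
\end{equation}
is a partial resolution by finitely generated projective modules. The same holds over $\mathbb{Q}$.

\subsection{Finiteness properties}

\begin{proof}[Proof of Theorem~\ref{main FP}]
By \eqref{eq resolution}, $\Gamma$ is of type $\mathrm{FP}_{n-2}(\mathbb{Q})$. Suppose that it is of type $\mathrm{FP}_{n-1}(\mathbb{Q})$. By Schanuel's lemma, the kernel of the first arrow of \eqref{eq resolution} is a finitely generated $\mathbb{C}\Gamma$-module. So is its quotient $\widetilde H_{n-2}(\cX)\cong H_{n-1}(\cZ_1,\cB)$. By Proposition~\ref{prop step}, $H_{n-2}(\cZ_2,\cB)=0$, so this module maps onto $H_{n-1}(\cZ_1,\cZ_2)$. By Lemma~\ref{lem step}, the latter is induced from the module $H_{n-1}(f_N)$ over the stabilizer $P$ of $N=e_1R$. Hence $H_{n-1}(f_N)$ is finitely generated over $\mathbb{C}P$.

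Put $U_d=\{e_1a:\deg a\leq d\}$ and $\cF_d=\cF(M,N,U_d)$. The poset $\cB(N)$ is a chain of two elements, and $\cW_N$ retracts onto the fibre over the smaller one. So $H_{n-1}(f_N)\cong\widetilde H_{n-2}(\cF_1)$.

The transition maps $\cF_1\to\cF_d$ are $P$-equivariant. They are surjective on homology, since a linear section of $N/U_1\to N/U_d$ yields a section of posets. For large $d$, any given finite subset of $\cF_1$ is mapped into $\{\sigma(C)+U_d\}\cong\cF(\bar M)$, which is acyclic. Finite generation therefore forces $\widetilde H_{n-2}(\cF_d)=0$ for large $d$.

However, let $c_1,\dots,c_{n-1}$ be a basis of $\bar M$ and let $v\in N\smallsetminus U_d$. The subspaces
\[U_d+\sum_{i\in I}k\,(\sigma(c_i)+\epsilon_iv),\qquad I\neq\emptyset,\quad\epsilon_i\in\{0,1\},\]
form the face poset of the boundary of a cross-polytope. This is an $(n-2)$-sphere in the $(n-2)$-dimensional complex $\cF_d$, so $\widetilde H_{n-2}(\cF_d)\neq0$. We have reached a contradiction.
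\end{proof}

\subsection{Unitary cohomology}

Let $n\geq3$. Let $\cY\subset\cX$ be the union of the translates of the simplex $\{\nu_1,\dots,\nu_n\}$. Since $\Gamma_0=\Gamma_n$, sending $\nu_0$ to $\nu_n$ defines an equivariant simplicial retraction $\cX\to\cY$.

\begin{lemma}\label{lem Y}
Let $q\geq3$ and let $\pi$ be a unitary representation of $\Gamma$. The cohomology of $\Hom_\Gamma(C_*(\cY),\pi)$ vanishes in degrees $1,\dots,n-2$.
\end{lemma}

\begin{proof}
For $\emptyset\neq I\subseteq\{1,\dots,n\}$, put $\Gamma_I=\bigcap_{s\in I}\Gamma_s$. The term of degree $j$ of the complex is $\bigoplus_{|I|=j+1}\pi^{\Gamma_I}$. The group $P_I=\Gamma_I\cap\GL_n(k)$ is a standard parabolic subgroup. If $n\in I$, then $\Gamma_I=P_I$. Otherwise $\Gamma_I=P_I\ltimes\{1+u\}$, where $u$ runs over the matrices with entries in $V$ supported in the rows $\leq\min I$ and the columns $>\max I$.

Let $B$ be the upper triangular subgroup of $\GL_n(k)$ and let $G_s=\Gamma_{\{1,\dots,n\}\smallsetminus\{s\}}$. The groups $G_1,\dots,G_{n-1}$ are the minimal parabolic subgroups properly containing $B$. The group $G_n$ is generated by $B$ and the elementary matrices with an entry of $V$ in position $(1,n)$. Conjugating the latter by permutation matrices of $P_I$, we see that $\Gamma_I$ is generated by $B$ and the $G_s$ with $s\notin I$. Our complex, augmented on the left, is therefore \eqref{eq koszul} for $\cH=\pi^B$ and $\cH_s=\pi^{G_s}$, with $j=n-1-|J|$.

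As $n\geq3$, the group $G=\langle G_s,G_t\rangle$ is finite. The cosine of $\cH_s$ and $\cH_t$ is the norm in $\pi$ of $e_{G_s}e_{G_t}-e_G$, where $e_H$ is the averaging idempotent of a finite group $H$. This is at most the norm in the regular representation of $G$, which is $\sqrt{\lambda}$ for the coset graph on $G/G_s\sqcup G/G_t$. By the description of the $\Gamma_I$, this graph is:
\begin{itemize}
\item complete bipartite, if $s-t\not\equiv\pm1\pmod n$;
\item the incidence graph of the projective plane, if $t=s+1<n$;
\item the graph $\mathcal{G}_V$, if $t=n$ and $s\in\{1,n-1\}$, since then $G=G_s\ltimes(k^2\otimes V)$.
\end{itemize}
By \eqref{eq GV} and $q\geq3$, we may take $c_{s,s+1}\leq1/2$ for all $s$ modulo $n$, with $c_{12}=\sqrt q/(q+1)<1/2$, and all the other $c_{st}$ equal to zero. The form of Lemma~\ref{lem angles} is then at least
\[\frac12\sum_{s\bmod n}\big(|y_s|-|y_{s+1}|\big)^2+(1-2c_{12})|y_1y_2|,\]
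so it is positive definite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main T}]
Extend \eqref{eq resolution} to a projective resolution $F_*$ of $\mathbb{C}$. There is a chain map $C_*(\cX)\to F_*$ which is the identity in degrees at most $n-2$. For $j\leq n-2$, it induces an injection
\[H^j(\Gamma,\pi)\longrightarrow H^j\big(\Hom_\Gamma(C_*(\cX),\pi)\big).\]
The modules $C_i(\cX)$ and $C_i(\cY)$ are projective. So this chain map is homotopic to a composite $C_*(\cX)\to C_*(\cY)\to F_*$. By Lemma~\ref{lem Y}, the injection is zero for $1\leq j\leq n-2$. Hence $H^j(\Gamma,\pi)=0$ in this range.

It remains to prove optimality. The group $\Lambda=\GL_n(k[x_1])$ is a retract of $\Gamma$, and it has a subgroup of finite index which is a lattice in $\SL_n(k(\!(x_1^{-1})\!))$. The building of the latter group carries non-zero square-summable cycles of top dimension \cite{Bor76}, so its cocompact lattices have a positive $\ell^2$-Betti number in degree $n-1$. The $\ell^2$-Betti numbers of two lattices in the same group are proportional \cite{Gab02}. Thus $H^{n-1}(\Lambda,\ell^2\Lambda)\neq0$. This group is a direct summand of $H^{n-1}(\Gamma,\ell^2\Lambda)$, so $\Gamma$ does not have property $[T_{n-1}]$.
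\end{proof}

\end{document}
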